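\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}
\newcommand{\N}{\mathrm{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\be}{\hat\beta^{\mathrm{E}}}
\newcommand{\pto}{\overset{p}{\longrightarrow}}
\newcommand{\dto}{\overset{d}{\longrightarrow}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Asymptotic efficiency in $p/n\to\kappa\in(0,1)$ logistic regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best accuracy that any procedure can guarantee in logistic regression when the ratio of covariates to observations tends to $\kappa\in(0,1)$ and the covariates are normal with unknown covariance matrix. A single constant $v_*$, the unique root of a scalar equation, takes the place of the inverse Fisher information. For inference on a fixed number of coefficients we prove a convolution theorem, a local minimax bound and a sharp power envelope. We also obtain the exact limits of the minimax risks for estimating the whole coefficient vector, for classification and for probability forecasting. One penalized likelihood estimator attains all these bounds. It needs no tuning, maximises a strictly concave function, and exists whether or not the data are separated. Maximum likelihood and Diaconis--Ylvisaker prior penalized likelihood are strictly inefficient, for every value of the shrinkage parameter. The lower bounds come from a prior on the coefficients and the covariance matrix that does not depend on the data, but reproduces Zellner's $g$-prior once the covariates are observed.
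\end{abstract}

\section{Introduction}

\subsection{Logistic regression}

We observe independent pairs $(x_i,y_i)\in\R^p\times\{0,1\}$ with
\begin{equation}\label{eq:model}
x_i\sim\N(0,\Sigma),\qquad \Pr(y_i=1\mid x_i)=\zeta'(\theta_0+x_i^\top\beta)\qquad(i=1,\dots,n),
\end{equation}
where $\zeta(z)=\log(1+e^z)$ and $\Sigma$ is positive definite and unknown. Let $X$ be the matrix with rows $x_i^\top$, and let $y$ be the vector of responses. Throughout,
\begin{equation}\label{eq:regime}
p/n\to\kappa\in(0,1),\qquad \beta^\top\Sigma\beta\to\gamma^2\in(0,\infty),\qquad \theta_0\in\R\text{ is fixed}.
\end{equation}

For fixed $p$, likelihood theory answers two questions. It gives the limit distribution of the maximum likelihood (ML) estimator. Through the theorems of H\'ajek and Le~Cam, it also shows that no other procedure does better (van der Vaart, 1998, Chapters 8 and 15). Under \eqref{eq:regime} the first question is well understood. This paper answers the second.

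\subsection{Maximum penalized likelihood under proportional asymptotics}

Cand\`es and Sur (2020) find the phase transition beyond which the ML estimate does not exist. Where it does exist, Sur and Cand\`es (2019) and Zhao et al.\ (2022) derive its bias and variance, and the corrections that make tests valid. Sterzinger and Kosmidis (2026) carry this theory across the phase transition with the maximum Diaconis--Ylvisaker prior penalized likelihood (MDYPL) estimator, which is ML applied to the responses $\alpha y_i+(1-\alpha)/2$. Sterzinger (2026) adds a fitted intercept. Chen et al.\ (2024) give moment estimators that are $\sqrt n$-consistent.

These methods have different variances. Sterzinger and Kosmidis (2026, Sections 4 and 5) minimise the MDYPL variance numerically over $\alpha$. They then find that, for isotropic covariates and large $\kappa$, the ridge estimator analysed by Salehi et al.\ (2019) is more accurate still. Such comparisons leave open how much further one can go.

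\subsection{Optimality under proportional asymptotics}\label{sec:earlier}

The sharp optimality results that we know of are of two kinds.

The first kind restricts the class of procedures. Bean et al.\ (2013) find the best convex loss for linear regression, and Dicker (2013) studies the best equivariant predictors in the normal linear model. Closest to our work, Taheri et al.\ (2020) bound the accuracy of unregularised convex M-estimators in binary regression, and construct a loss that attains the bound provided that it is convex.

The second kind takes $\Sigma$ as known. Barbier et al.\ (2019) compute Bayes risks in generalised linear models with isotropic covariates. Advani and Ganguli (2016), Aubin et al.\ (2020) and Taheri et al.\ (2021) relate such risks to regularised M-estimation.

The two kinds give different constants, and neither answers the question for model \eqref{eq:model}. There $\Sigma$ is unknown, but a procedure is free to learn about it and to regularise accordingly. Invariance does not settle the matter. The model is invariant under the general linear group, but that group is not amenable and the Hunt--Stein theorem does not apply. For example, the best equivariant estimator of $\Sigma$ itself is not minimax (James and Stein, 1961).

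\subsection{Our contribution}

For every $\kappa\in(0,1)$, $\gamma>0$ and $\theta_0$, we: 1) prove efficiency bounds for all tests and estimators of a fixed set of coefficients; 2) find the exact minimax risks for estimation of $\beta$, classification and probability forecasting; 3) show that one estimator attains all the bounds, with no knowledge of $\Sigma$, $\gamma$ or $\theta_0$; and 4) show that ML and MDYPL, in the model without intercept, never attain them. The lower bounds hold even if the condition number of $\Sigma$ is required to grow arbitrarily slowly.

For $\theta_0=0$, our constant and our loss are, in other notation, those of Taheri et al.\ (2020). The main new fact is that their bound for convex M-estimators is the limit for \emph{all} procedures when $\Sigma$ is unknown.

The proof rests on the $g$-prior of Zellner (1986), under which $X\beta$ is isotropic normal in the column space of $X$. That prior depends on the data, so it cannot be used in a minimax argument as it stands. We construct a proper prior on $(\beta,\Sigma)$ under which the conditional law of $X\beta$ given $X$ is within relative entropy $o(n)$ of the $g$-prior. A transport inequality shows that this weak approximation is enough to determine the Fisher information and the predictive distributions.

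The triangular form of the prior and its variance profile have a precedent in the proof by Giri and Kiefer (1964) that Hotelling's test is locally minimax. We analyse the $g$-prior posterior by leaving out one observation, as is standard for log-concave Gibbs measures (Talagrand, 2011, Chapter 3; see also S\'aenz and Sur, 2026). All proofs are in the Supplementary Material that follows the main text.

\section{An efficient penalized likelihood}\label{sec:estimator}

Write
\[
f(y\mid z)=\exp\{y(\theta_0+z)-\zeta(\theta_0+z)\},\qquad \psi(y,z)=\partial_z\log f(y\mid z)=y-\zeta'(\theta_0+z).
\]
For $v>0$, consider the scalar experiment
\begin{equation}\label{eq:scalar}
Z\sim\N(0,\gamma^2),\qquad Y\mid Z\sim f(\cdot\mid Z),\qquad U=Z+\sqrt{\kappa v}\,G,
\end{equation}
where $G\sim\N(0,1)$ is independent of $(Z,Y)$. Here $Z$ stands for a linear predictor and $U$ for an unbiased prediction of it from the other observations. Define $v_*$ as the solution in $v$ of
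\begin{equation}\label{eq:fixed}
\frac1{\E\var(Z\mid Y,U)}=\frac1{\gamma^2}+\frac1{\kappa(1-\kappa)v}\,,
\end{equation}
and put
\[
g=\frac{\gamma^2}{\kappa},\qquad s_*=\frac{\kappa v_*\gamma^2}{\gamma^2+\kappa v_*},\qquad \mu_*=\frac{\gamma^2}{\gamma^2+\kappa(1-\kappa)v_*}.
\]
We replace the log-likelihood contribution $\log f(y\mid u)$ by
\begin{equation}\label{eq:loss}
\ell_*(y,u)=\min_{m\in\R}\Big\{\log\E f(y\mid m+\sqrt{s_*}\,G)+\frac{(u-m)^2}{2s_*}\Big\},
\end{equation}
penalize by the logarithm of the $g$-prior, and rescale:
\begin{equation}\label{eq:est}
\hat b=\arg\max_{b\in\R^p}\Big\{\sum_{i=1}^n\ell_*(y_i,x_i^\top b)-\frac{\|Xb\|^2}{2g}\Big\},\qquad \be=\hat b/\mu_*.
\end{equation}

\begin{proposition}\label{prop:scalar}
For every $\kappa\in(0,1)$, $\gamma>0$ and $\theta_0\in\R$, equation \eqref{eq:fixed} has exactly one solution $v_*\in(0,\infty)$, and $v_*$ is continuous in $(\kappa,\gamma,\theta_0)$. The function $\ell_*(y,\cdot)$ is concave and continuously differentiable, with derivative bounded by one in absolute value.
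\end{proposition}

Hence $\be$ exists and is unique whenever $X$ has full rank. It depends on the three constants $(\kappa,\gamma,\theta_0)$. Section~\ref{sec:constants} shows that they can be replaced by estimates at no asymptotic cost.

\section{Asymptotic behaviour of the estimator}

For a set $I$ of $k$ indices, with $k$ fixed, define
\[
\Gamma_I=\var(x_{i,I}\mid x_{i,-I})=\{(\Sigma^{-1})_{II}\}^{-1},\qquad
\hat\Gamma_I=\frac{[\{(X^\top X)^{-1}\}_{II}]^{-1}}{n-p+k}.
\]
For $I=\{j\}$, $\Gamma_I$ is the conditional variance denoted $\tau_j^2$ by Zhao et al.\ (2022).

\begin{theorem}\label{thm:upper}
Consider model \eqref{eq:model} under \eqref{eq:regime}, with any sequence of positive definite $\Sigma$. Then
\begin{equation}\label{eq:aggregate}
\beta^\top\Sigma(\be-\beta)\pto0,\qquad(\be-\beta)^\top\Sigma(\be-\beta)\pto\kappa v_*.
\end{equation}
If $h_n=\sqrt n\,\Gamma_I^{1/2}\beta_I$ is bounded, then
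\[
\sqrt n\,\Gamma_I^{1/2}(\be_I-\beta_I)\dto\N(0,v_*I_k).
\]
If $h_n\to h$, the Wald statistic $W_I=n(\be_I)^\top\hat\Gamma_I\be_I/v_*$ converges in distribution to $\chi^2_k(\|h\|^2/v_*)$.
\end{theorem}

Here $\chi_k^2(\cdot)$ is the noncentral chi-squared distribution. Coefficients of order $n^{-1/2}$ are also the setting of the coordinatewise results of Zhao et al.\ (2022) and Sterzinger and Kosmidis (2026).

\section{Efficiency bounds}

\subsection{Preamble}

For $1\le K\le\infty$, let
\[
\Theta_n(K)=\big\{(\beta,\Sigma):\ \lambda_{\max}(\Sigma)/\lambda_{\min}(\Sigma)\le K,\ \ |\beta^\top\Sigma\beta-\gamma^2|\le n^{-1/4}\big\}.
\]
For $h\in\R^k$, let $\Theta_n(K,h)$ be the subset on which $\Gamma_I=I_k$ and $\beta_I=h/\sqrt n$. The competing procedures are arbitrary measurable functions of the data, and they may use the true $\kappa$, $\gamma$ and $\theta_0$.

In this section $K_n$ is any sequence with $K_n\to\infty$. It may grow arbitrarily slowly, or it may equal $\infty$.

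\subsection{Inference}

The first theorem says that inference on $\beta_I$ is at least as hard as inference on $h$ from one observation of $\N(h,v_*I_k)$.

\begin{theorem}\label{thm:lan}
For each $h\in\R^k$ and all large $n$ there is a prior on $\Theta_n(K_n,h)$ such that the resulting marginal laws $P_{n,h}$ of $(X,y)$ satisfy, under $P_{n,0}$,
\[
\log\frac{dP_{n,h}}{dP_{n,0}}=h^\top S_n-\frac{\|h\|^2}{2v_*}+o_p(1),\qquad S_n\dto\N(0,v_*^{-1}I_k),
\]
where the statistic $S_n$ does not depend on $h$.
\end{theorem}

Let $\Phi$ be the standard normal distribution function, and let $z_{1-a}$ and $\chi^2_{k,1-a}$ be the $(1-a)$-quantiles of $\N(0,1)$ and $\chi^2_k$.

\begin{corollary}\label{cor:inference}
\leavevmode
\begin{enumerate}
\item[(a)] \emph{Power envelope.} Let $\phi_n$ be tests with $\limsup_n\sup_{\Theta_n(K_n,0)}\E\phi_n\le a$, where $0<a<1$. Then, for all $h$ and all $c>0$,
\begin{align*}
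\limsup_n\inf_{\Theta_n(K_n,h)}\E\phi_n&\le\Phi\big(\|h\|/\sqrt{v_*}-z_{1-a}\big),\\
\limsup_n\inf_{\|h\|=c}\ \inf_{\Theta_n(K_n,h)}\E\phi_n&\le\Pr\{\chi_k^2(c^2/v_*)>\chi^2_{k,1-a}\}.
\end{align*}
\item[(b)] \emph{Convolution theorem.} Suppose that $\sqrt n(\tilde\beta_I-\beta_I)$ converges in distribution to one law $L$ along every sequence of parameters in $\Theta_n(K,h)$, for every fixed $K<\infty$ and $h$. Then $L$ is the convolution of $\N(0,v_*I_k)$ with a probability measure.
\item[(c)] \emph{Local minimax bound.} Let $l\ge0$ have closed, convex and symmetric sublevel sets. For any estimators $\tilde\beta_I$,
\[
\lim_{c\to\infty}\liminf_n\sup_{\|h\|\le c}\ \sup_{\Theta_n(K_n,h)}\E\, l\{\sqrt n(\tilde\beta_I-\beta_I)\}\ge\int l\,d\N(0,v_*I_k).
\]
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:upper} holds along every sequence of parameters, so it holds uniformly over $\Theta_n(\infty,h)$ for bounded $h$. All the bounds are therefore sharp. The one-sided test based on $h^\top\be_I$ attains the first bound in (a), and the Wald test attains the second. The estimator $\be_I$ attains (b), and it attains (c) for bounded continuous $l$.

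\subsection{Estimation and prediction}

Let $(x_0,y_0)$ be a new observation from \eqref{eq:model}. Take $v=v_*$ in \eqref{eq:scalar} and put $q(u)=\Pr(Y=1\mid U=u)$.

\begin{theorem}\label{thm:minimax}
As $n\to\infty$,
\begin{align}
\inf_{\tilde\beta}\sup_{\Theta_n(K_n)}\E(\tilde\beta-\beta)^\top\Sigma(\tilde\beta-\beta)&\to\frac{\kappa v_*\gamma^2}{\gamma^2+\kappa v_*},\label{eq:mm1}\\
\inf_{\tilde y}\sup_{\Theta_n(K_n)}\Pr(\tilde y\ne y_0)&\to\E\min\{q(U),1-q(U)\},\label{eq:mm2}\\
\inf_{\tilde q}\sup_{\Theta_n(K_n)}\E\big[-\log\{\tilde q^{\,y_0}(1-\tilde q)^{1-y_0}\}\big]&\to\E\big[-\log\{q(U)^{Y}(1-q(U))^{1-Y}\}\big].\label{eq:mm3}
\end{align}
Here $\tilde\beta$ ranges over all functions of $(X,y)$, while $\tilde y\in\{0,1\}$ and $\tilde q\in[0,1]$ range over all functions of $(X,y,x_0)$. The limits are attained by
\[
\tilde\beta=\frac{\gamma^2}{\gamma^2+\kappa v_*}\be,\qquad\tilde q=q(x_0^\top\be),\qquad\tilde y=1\{\tilde q>1/2\}.
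\]
\end{theorem}

Since $K_n$ is arbitrary, for each $\epsilon>0$ there is a finite $K$ such that the three minimax risks over $\Theta_n(K)$ are within $\epsilon$ of these limits for all large $n$.

\section{Comparison to other methods}

\subsection{Maximum likelihood and MDYPL}

Let $\theta_0=0$ and $\alpha\in(0,1]$, where $\alpha=1$ gives ML. Put $Y^*=\alpha Y+(1-\alpha)/2$ and
\[
Z_*=\mu Z+\sqrt\kappa\,\sigma G,\qquad Q=Y^*-\zeta'\{\mathrm{prox}_{b\zeta}(Z_*+bY^*)\},
\]
where $\mathrm{prox}_{b\zeta}(x)$ is the solution $u$ of $u+b\zeta'(u)=x$. The map $(Z,Y,G)\mapsto(-Z,1-Y,-G)$ preserves the joint law and changes the sign of $Q$. With this symmetry, the state evolution equations of Sterzinger and Kosmidis (2026, Section 3.2) read
\begin{equation}\label{eq:se}
\E(ZQ)=0,\qquad -b\E(\partial Q/\partial Z_*)=\kappa,\qquad b^2\E Q^2=\kappa^2\sigma^2.
\end{equation}
By their Theorem 3.3, the counterpart of $v_*$ for the rescaled MDYPL estimator is $\sigma^2/\mu^2$.

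\begin{proposition}\label{prop:dy}
For every $\kappa$, $\gamma$ and $\alpha$, each solution of \eqref{eq:se} with $\mu,b,\sigma>0$ satisfies $\sigma^2/\mu^2>v_*$.
\end{proposition}

So, whatever the choice of $\alpha$, intervals based on $\be$ are asymptotically shorter than those based on MDYPL, and the associated $Z$-tests are more powerful.

\subsection{Ridge regression and known covariance}

For the experiment \eqref{eq:scalar} with $\var(Z\mid U)=s$, let $J(s)=\E[\E\{\psi(Y,Z)\mid Y,U\}^2]$. Section~\ref{sec:S-scalar} shows that
\begin{equation}\label{eq:price}
\frac1{v_*}=\kappa\Big(\frac1{s_*}-\frac1{\gamma^2}\Big)=\Big(1-\frac{\kappa s_*}{\gamma^2}\Big)J(s_*).
\end{equation}
As $\kappa\to0$, this tends to the classical information $\E\zeta''(\theta_0+Z)$.

When $\Sigma$ is known, the Bayes risk $s$ under an isotropic normal prior solves $\kappa(1/s-1/\gamma^2)=J(s)$ (Barbier et al., 2019). The factor $1-\kappa s_*/\gamma^2$, which lies in $(1-\kappa,1)$, is therefore the cost of not knowing $\Sigma$. Ridge regression can avoid part of that cost when its penalty happens to match $\Sigma$. By Theorem~\ref{thm:minimax}, no penalty and no tuning rule can avoid any of it for all $\Sigma$.

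\section{Estimation of unknown constants}\label{sec:constants}

We estimate $\kappa$ by $\hat\kappa=p/n$, and $(\theta_0,\gamma)$ by moments, in the spirit of Chen et al.\ (2024) and Sterzinger (2026). Let $\bar y$ be the mean response and $P$ the projection onto the column space of $X$. Let $(\hat\theta,\hat\gamma)$ solve
\begin{equation}\label{eq:mom}
\E\zeta'(\theta+\gamma G)=\bar y,\qquad
\E\{G\zeta'(\theta+\gamma G)\}=\Big(\frac{y^\top Py/n-\hat\kappa\bar y}{1-\hat\kappa}\Big)_+^{1/2}.
\end{equation}
The left-hand sides form the gradient of the strictly convex function $\E\zeta(\theta+\gamma G)$, so there is at most one solution. If there is none with $\gamma>0$, set $(\hat\theta,\hat\gamma)=(0,1)$.

\begin{proposition}\label{prop:plug}
Under the conditions of Theorem~\ref{thm:upper}, $(\hat\theta,\hat\gamma)\pto(\theta_0,\gamma)$. Theorem~\ref{thm:upper} remains true when $\be$ and $W_I$ are computed with $(\hat\kappa,\hat\gamma,\hat\theta)$. For the corresponding versions of the rules in Theorem~\ref{thm:minimax}, the risks conditional on $(X,y)$ converge in probability to the limits \eqref{eq:mm1}--\eqref{eq:mm3}.
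\end{proposition}

\section{Concluding remarks}

With unknown covariance, the same constant $v_*$ governs testing, estimation and prediction, and the same estimator is optimal for all three. The phase transition for the existence of the ML estimate plays no part in the bounds.

The results have three limitations. First, the bounds concern the worst case over the nuisance parameters. A procedure may do better at particular $(\beta,\Sigma)$, and we have not found the exact constants for a fixed finite bound $K$ on the condition number. Second, the inference results concern coefficients of order $n^{-1/2}$. For coefficients of constant order, the error in estimating $\gamma$ would also contribute. Third, the lower bounds apply to every class of covariate distributions that contains the normal ones, but we have proved attainment only for normal covariates.

\clearpage
\setcounter{section}{0}
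\renewcommand{\thesection}{S\arabic{section}}
\section*{Supplementary Material}

\section{Notation and standard results}

Scalar functions act on vectors coordinatewise. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $\KL$ for relative entropy, and $W_2$ for the quadratic Wasserstein distance. Probability measures on $\R$ carry the weak topology. For such a measure $\pi$, let $T_y\pi$ be the probability measure proportional to $f(y\mid z)\pi(dz)$. Note that $|\psi|\le1$ and $-1/4\le\partial_z\psi<0$.

We use the following published results.
\begin{enumerate}
\item[(F1)] Let $\nu$ have a density proportional to $e^{-V}$ on a Euclidean space, with $\nabla^2V\succeq I/c$. Then $\var_\nu F\le c\int\|\nabla F\|^2d\nu$ (Brascamp and Lieb, 1976).
\item[(F2)] For the same $\nu$ and any probability measure $\nu'$, $W_2^2(\nu',\nu)\le2c\KL(\nu'\,\|\,\nu)$ (Otto and Villani, 2000).
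\item[(F3)] The singular values of an $N\times d$ standard normal matrix, $N\ge d$, lie within $\sqrt d+t$ of $\sqrt N$ with probability at least $1-2e^{-t^2/2}$ (Davidson and Szarek, 2001).
\item[(F4)] If $A$ has all moments and $G\sim\N(0,1)$ is independent of $A$, then, for $\lambda>0$ (Guo et al., 2011),
\[
\frac{d}{d\lambda}\E\var(A\mid\sqrt\lambda A+G)=-\E\{\var(A\mid\sqrt\lambda A+G)^2\}.
\]
\end{enumerate}

\section{The scalar experiment}\label{sec:S-scalar}

For $s\in[0,\gamma^2]$, let $\mathcal E_s$ be the experiment
\[
M\sim\N(0,\gamma^2-s),\qquad Z\mid M\sim\N(M,s),\qquad Y\mid Z,M\sim f(\cdot\mid Z).
\]
For $0<s<\gamma^2$ this is \eqref{eq:scalar}, with $1/s=1/\gamma^2+1/(\kappa v)$ and $M=\E(Z\mid U)=(1-s/\gamma^2)U$.

The law of $Z$ given $(Y,M)=(y,m)$ is $T_y\N(m,s)$. Let $R_s(y,m)$ be the mean of $\psi(y,\cdot)$ under this law. Integration by parts shows that the law has mean $m+sR_s(y,m)$, and by (F1) its variance is at most $s$. Put
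\[
R=R_s(Y,M),\qquad\hat Z=M+sR,\qquad J(s)=\E R^2,\qquad e(s)=\E\var(Z\mid Y,M).
\]
Since $\E(R\mid M)=0$, we have $\E(\hat ZR)=sJ(s)$, $\E\hat Z^2=\gamma^2-s+s^2J(s)$ and $e(s)=s\{1-sJ(s)\}$. Also $J(s)>0$, because $R$ has the sign of $2Y-1$. Define the continuous function
\begin{equation}\label{eq:D}
D(s)=\E\{\hat Z(R-\hat Z/g)\}=1-\kappa-(1-s/g)\{1-sJ(s)\},\qquad s\in[0,\gamma^2].
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:scalar}]
The right-hand side of \eqref{eq:fixed} equals $(1/s-1/g)/(1-\kappa)$, and $D(s)=1-\kappa-(1/s-1/g)e(s)$. So $D(s)$ has the sign of the left-hand side of \eqref{eq:fixed} minus the right-hand side.

Write $1/s=1/\gamma^2+\lambda$ and apply (F4) conditionally on $Y$. This gives
\[
\frac{d}{d\lambda}\frac{e(s)}s=e(s)-\frac1s\E\{\var(Z\mid Y,M)^2\}\ge0.
\]
Thus $1-sJ(s)=e(s)/s$ is positive and nonincreasing in $s$. As $1-s/g$ is positive and strictly decreasing, $D$ is strictly increasing. Moreover $D(0)=-\kappa<0$ and $D(\gamma^2)=(1-\kappa)\gamma^2J(\gamma^2)>0$. So $D$ has a unique zero $s_*\in(0,\gamma^2)$. The zero is continuous in $(\kappa,\gamma,\theta_0)$, because $D$ is jointly continuous and strictly increasing in $s$.

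Now take $s=s_*$. The derivative of $m\mapsto m+sR_s(y,m)$ is the variance of $T_y\N(m,s)$ divided by $s$, which lies in $(0,1]$. Since $|R_s|\le1$, this map is an increasing bijection of $\R$, and $R_s(y,\cdot)$ is nonincreasing. The function minimised in \eqref{eq:loss} has derivative $\{m+sR_s(y,m)-u\}/s$ in $m$. So the minimiser solves $m+sR_s(y,m)=u$, and
\begin{equation}\label{eq:lossder}
\ell_*'\{y,\,m+sR_s(y,m)\}=R_s(y,m),
\end{equation}
where the prime denotes the derivative in $u$. Hence $\ell_*'$ is nonincreasing in $u$, bounded by one, and jointly continuous in $(u,\kappa,\gamma,\theta_0)$.
\end{proof}

At $s=s_*$, the variable $W=R-\hat Z/g$ is orthogonal to $\hat Z$. Therefore
\begin{equation}\label{eq:info}
\E W^2=\E(WR)=\frac{\E\{W(\hat Z-M)\}}{s_*}=\frac{\E M^2}{gs_*}=\kappa\Big(\frac1{s_*}-\frac1{\gamma^2}\Big)=\frac1{v_*}.
\end{equation}
Since also $\E(WR)=(1-s_*/g)J(s_*)$, this proves \eqref{eq:price}.

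\section{The posterior under Zellner's prior}\label{sec:S-ref}

The \emph{reference model} $\mathsf P_n$ gives $(\beta,X,y)$ a joint density proportional to
\begin{equation}\label{eq:ref}
\exp\Big\{-\frac12\|X\|_F^2-\frac1{2g}\|X\beta\|^2\Big\}\prod_{i=1}^nf(y_i\mid x_i^\top\beta).
\end{equation}
It has two descriptions.

In the first, the column space $\mathcal V$ of $X$ is uniformly distributed, and $\eta=X\beta$ has law $\N(0,gP)$ given $X$, where $P$ projects onto $\mathcal V$. The posterior $\nu^0_{\mathcal V,y}$ of $\eta$ depends only on $(\mathcal V,y)$. It satisfies the hypothesis of (F1) and (F2) on $\mathcal V$ with $c=g$.

In the second, $\beta$ has density proportional to $(1+\|\beta\|^2/g)^{-n/2}$. Given $\beta$, the data follow \eqref{eq:model} with covariance $\Sigma_\beta=(I+\beta\beta^\top/g)^{-1}$. Here $\|\beta\|^2/g$ is a ratio of independent $\chi^2_p$ and $\chi^2_{n-p}$ variables, so
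\[
\|\beta\|^2\pto\rho:=\frac{\gamma^2}{1-\kappa},\qquad\beta^\top\Sigma_\beta\beta\pto\frac{\rho g}{\rho+g}=\gamma^2.
\]
By (F3), all singular values of $X$ are of order $\sqrt n$ with probability tending to one.

Let $\bar\beta$, $\hat\eta=X\bar\beta$ and $r$ be the posterior means of $\beta$, $\eta$ and $\psi(y,\eta)$. Let $\pi_1$ be the posterior law of $\eta_1$. The gradient of the log posterior density has posterior mean zero. Hence $X^\top(r-\hat\eta/g)=0$, that is,
\begin{equation}\label{eq:exact}
Pr=\hat\eta/g.
\end{equation}

\begin{lemma}\label{lem:ref}
Under $\mathsf P_n$, with $(Y,M,\hat Z,R)$ from $\mathcal E_{s_*}$:
\begin{enumerate}
\item[(a)] $(y_1,\pi_1,\hat\eta_1,r_1)\dto(Y,\,T_Y\N(M,s_*),\,\hat Z,\,R)$;
\item[(b)] $\|\bar\beta\|^2\pto\mu_*\rho$ and $\bar\beta^\top\beta\pto\mu_*\rho$;
\item[(c)] $A_n:=\|(I-P)r\|^2/n\pto1/v_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
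\emph{Step 1: removing one observation.} Let $\mathcal D=(x_i,y_i)_{i\ge2}$, and define a law $\mathsf P'$ as follows. The pair $(\beta,\mathcal D)$ follows \eqref{eq:ref} with $n-1$ observations, $x_1\sim\N(0,I_p)$ is independent of it, and $y_1\sim f(\cdot\mid\eta_1)$. Then
\begin{equation}\label{eq:tilt}
\frac{d\mathsf P_n}{d\mathsf P'}=c_n\exp\{-\eta_1^2/(2g)\},\qquad c_n\to(1+\rho/g)^{1/2}.
\end{equation}
This density is bounded, so $o_p$ and $O_p$ statements pass from $\mathsf P'$ to $\mathsf P_n$. We work under $\mathsf P'$ until Step 4.

Let $\langle\cdot\rangle$ denote the average over independent draws $b,b'$ from the law of $\beta$ given $\mathcal D$. Put $\bar b=\langle b\rangle$ and $t_n=\langle\|b-\bar b\|^2\rangle$. With probability tending to one, this law satisfies (F1) with $c=O(1/n)$. So its covariance matrix has norm $O_p(1/n)$, $t_n=O_p(1)$, and
\begin{equation}\label{eq:overlap}
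\big\langle(\|b-\bar b\|^2-t_n)^2\big\rangle=O_p(1/n),\qquad\big\langle\{(b-\bar b)^\top(b'-\bar b)\}^2\big\rangle=O_p(1/n).
\end{equation}
The vector $\beta$ is itself such a draw, and $\|\beta\|^2\pto\rho$. It follows that $\|\bar b\|=O_p(1)$ and
\begin{equation}\label{eq:nish}
\bar b^\top(\beta-\bar b)\pto0,\qquad\|\bar b\|^2+t_n\pto\rho.
\end{equation}

\emph{Step 2: the projection on $x_1$ is normal.} This is the argument of Diaconis and Freedman (1984). For $\xi\in\R$, let $\varphi_n(\xi)=\langle\exp\{i\xi x_1^\top(b-\bar b)\}\rangle$. Integrating over $x_1$ gives
\[
\E\{\varphi_n(\xi)\mid\mathcal D\}=\big\langle e^{-\xi^2\|b-\bar b\|^2/2}\big\rangle,\qquad
\E\{|\varphi_n(\xi)|^2\mid\mathcal D\}=\big\langle e^{-\xi^2\|b-b'\|^2/2}\big\rangle.
\]
By \eqref{eq:overlap}, $\varphi_n(\xi)-e^{-\xi^2t_n/2}\pto0$. Let $\pi_n'$ be the law of $x_1^\top b$ under $\langle\cdot\rangle$, which is the law of $\eta_1$ given $(\mathcal D,x_1)$. Then the L\'evy distance between $\pi'_n$ and $\N(x_1^\top\bar b,t_n)$ tends to zero in probability.

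\emph{Step 3: restoring the observation.} The $\mathsf P_n$-posterior given all the data is $\langle\cdot\rangle$ reweighted by $w(x_1^\top b)$, where
\[
w(z)=e^{-z^2/(2g)}f(y_1\mid z)\in(0,1].
\]
By Step 2, $1/\langle w\rangle=O_p(1)$. Let $F$ be a vector-valued $L$-Lipschitz function of $b$. Applying the Cauchy--Schwarz inequality and (F1) to each one-dimensional projection of $F$ gives
\[
\Big\|\frac{\langle Fw\rangle}{\langle w\rangle}-\langle F\rangle\Big\|=O_p(Ln^{-1/2}).
\]
With $F(b)=b$ we get $\|\bar\beta-\bar b\|\pto0$.

Next take $F(b)=\{\psi(y_i,x_i^\top b)-x_i^\top b/g\}_{i\ge2}$, for which $L=O_p(\sqrt n)$. By \eqref{eq:exact}, $A_n=\|r-\hat\eta/g\|^2/n$, and clearly $A_n\le1$. The first coordinate contributes $O_p(1/n)$ to $A_n$. Hence $A_n-A_n'\pto0$, where $A'_n=\|\langle F\rangle\|^2/n$ is a function of $\mathcal D$.

\emph{Step 4: subsequential limits.} Take any subsequence along which $(t_n,A_n')$ converges in distribution, say to $(t,A)$. By \eqref{eq:nish}, $t\in[0,\rho]$. Under $\mathsf P'$, the variables $(x_1^\top\bar b,\pi_n',\eta_1,y_1)$ converge jointly with these to $(M',\N(M',t),Z,Y)$. Given $(t,A)$, we have $M'\sim\N(0,\rho-t)$, $Z\mid M'\sim\N(M',t)$ and $Y\sim f(\cdot\mid Z)$.

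By \eqref{eq:tilt}, the limit under $\mathsf P_n$ is this law reweighted by $e^{-Z^2/(2g)}$. Given $(t,A)$, the pair $(M',Z)$ is then still centred normal, now with $\var Z=\gamma^2$ and
\[
Z\mid M'\sim\N(M,s),\qquad s=\frac{tg}{t+g},\qquad M=\frac{gM'}{t+g}.
\]
So $(M,Z,Y)$ follows $\mathcal E_s$ given $(s,A)$.

The measure $\pi_1$ is $\pi_n'$ reweighted by $w$, and $zw(z)$ is bounded and continuous. Therefore $(y_1,\pi_1,\hat\eta_1,r_1)$ converges, jointly with the preceding variables, to $(Y,T_Y\N(M,s),\hat Z,R)$. Second moments also converge, since $\E\hat\eta_1^4\le\E\eta_1^4\le3g^2$.

\emph{Step 5: identifying $s$ and $A$.} Let $s_n$ be the value of $tg/(t+g)$ at $t=(\rho-\|\bar\beta\|^2)_+$. It is a symmetric function of the observations. By \eqref{eq:nish} and Step 3, it converges to $s$ jointly with the other variables.

By \eqref{eq:exact}, $\sum_i\hat\eta_i(r_i-\hat\eta_i/g)=0$. Multiply by $D(s_n)$, take expectations, and use exchangeability and \eqref{eq:D}:
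\[
0=\E\{D(s_n)\,\hat\eta_1(r_1-\hat\eta_1/g)\}\to\E\{D(s)^2\}.
\]
Hence $s=s_*$ almost surely, which proves (a).

It follows that $1/t=1/s_*-1/g=1/\rho+1/(\kappa v_*)$, so $\rho-t=\mu_*\rho$. With \eqref{eq:nish} and Step 3, this proves (b).

Finally, for $j=0,1$, exchangeability and \eqref{eq:info} give
\[
\E A_n^{j+1}=\E\{A_n^j(r_1-\hat\eta_1/g)^2\}\to\E(A^j)/v_*.
\]
So $A$ has mean $1/v_*$ and variance zero, which proves (c). None of these limits depends on the subsequence.
\end{proof}

\section{Proofs of Theorem~\ref{thm:upper} and Proposition~\ref{prop:plug}}

\emph{Equivariance.} Replacing $X$ by $XB$, with $B$ invertible, replaces $\be$ by $B^{-1}\be$ and leaves $(\hat\theta,\hat\gamma)$ unchanged. As in Zhao et al.\ (2022), whitening and rotational invariance then give
\begin{equation}\label{eq:rep}
\Sigma^{1/2}\be=\mu_n\Sigma^{1/2}\beta+\sigma_nu_n,
\end{equation}
where $u_n$ is uniform on the unit sphere of $(\Sigma^{1/2}\beta)^\perp$. The law of $(\mu_n,\sigma_n)$ depends on $(\beta,\Sigma)$ only through $\gamma_n^2=\beta^\top\Sigma\beta$. This holds with true or with estimated constants. Statement \eqref{eq:aggregate} is equivalent to
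\begin{equation}\label{eq:musigma}
\mu_n\pto1,\qquad\sigma_n^2\pto\kappa v_*.
\end{equation}

\emph{Stability.} The objective in \eqref{eq:est} is $(1/g)$-strongly concave as a function of $Xb\in\mathcal V$. So, for every $b$,
\begin{equation}\label{eq:stab}
\|X(\hat b-b)\|\le g\,\big\|P\{\ell_*'(y,Xb)-Xb/g\}\big\|.
\end{equation}
Taking $b=0$ gives $\|X\hat b\|\le g\sqrt n$. Thus at most $g^2n/C^2$ coordinates of $X\hat b$ exceed $C$ in absolute value.

Now change $o_p(n)$ of the responses, and change the constants $(\kappa,\gamma,\theta_0)$ by $o_p(1)$. Apply \eqref{eq:stab} to the new problem, with $b$ equal to the old maximiser. Since $\ell_*'$ is bounded and jointly continuous, the right-hand side is $o_p(\sqrt n)$. By (F3), $\Sigma^{1/2}\be$ changes by $o_p(1)$.

\emph{Proof of \eqref{eq:musigma}.} First work under $\mathsf P_n$, with the true constants. By Lemma~\ref{lem:ref}(a) and \eqref{eq:lossder},
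\[
n^{-1}\E\|\ell_*'(y,\hat\eta)-r\|^2=\E\{\ell_*'(y_1,\hat\eta_1)-r_1\}^2\to0.
\]
So \eqref{eq:exact} and \eqref{eq:stab} give $\|\hat b-\bar\beta\|\pto0$.

By Lemma~\ref{lem:ref}(b), the coefficient of $\beta$ in the orthogonal decomposition of $\hat b$ tends to $\mu_*$. The squared norm of the remainder tends to $\rho\mu_*(1-\mu_*)=\mu_*^2\kappa v_*$. The matrix $\Sigma_\beta$ has $\beta$ as an eigenvector and is the identity on $\beta^\perp$. Hence \eqref{eq:musigma} holds under $\mathsf P_n$.

The law $\mathsf P_n$ is a mixture of models \eqref{eq:model} with a random signal strength $\gamma_n'\pto\gamma$. To pass to a deterministic $\gamma_n\to\gamma$, use equivariance to realise both models with one standard normal matrix, independent of $\gamma_n'$. Take coefficient vectors $\gamma_ne_1$ and $\gamma_n'e_1$, and generate the responses from common uniform variables. The two response vectors differ in $o_p(n)$ places. By stability, \eqref{eq:musigma} holds for $\gamma_n$.

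\emph{Coordinates.} Let $B$ consist of the rows of $\Sigma^{-1/2}$ indexed by $I$, multiplied on the left by $\Gamma_I^{1/2}$. Then $BB^\top=I_k$ and $B\Sigma^{1/2}\beta=h_n/\sqrt n\to0$. Hence $\sqrt p\,Bu_n\dto\N(0,I_k)$. By \eqref{eq:rep} and \eqref{eq:musigma},
\[
\sqrt n\,\Gamma_I^{1/2}(\be_I-\beta_I)=(\mu_n-1)h_n+\sigma_n\sqrt n\,Bu_n\dto\N(0,v_*I_k).
\]
The matrix $(n-p+k)\hat\Gamma_I$ is Wishart with $n-p+k$ degrees of freedom and scale $\Gamma_I$. So $\Gamma_I^{-1/2}\hat\Gamma_I\Gamma_I^{-1/2}\pto I_k$, and the limit of $W_I$ follows. This proves Theorem~\ref{thm:upper}.

\emph{Estimated constants.} Put $m_0=\E\zeta'(\theta_0+\gamma G)$ and $m_1=\E\{G\zeta'(\theta_0+\gamma G)\}>0$. Given $(X\beta,y)$, the column space of $X$ is spanned by $X\beta$ and a uniformly distributed $(p-1)$-dimensional subspace of $(X\beta)^\perp$. Hence
\[
\bar y\pto m_0,\qquad y^\top Py/n\pto m_1^2+\kappa(m_0-m_1^2).
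\]
The right-hand sides of \eqref{eq:mom} therefore converge to $(m_0,m_1)$. The Hessian of $\E\zeta(\theta+\gamma G)$ is positive definite, so its gradient is a diffeomorphism onto an open set. This gives $(\hat\theta,\hat\gamma)\pto(\theta_0,\gamma)$.

By stability and Proposition~\ref{prop:scalar}, \eqref{eq:musigma} also holds with estimated constants. The argument for coordinates used only \eqref{eq:rep} and \eqref{eq:musigma}, so it applies unchanged. The last assertion of Proposition~\ref{prop:plug} is proved in Section~\ref{sec:S-minimax}. \qed

\section{A least favourable prior}\label{sec:S-prior}

\subsection{Construction}

Let $k\ge0$, take $I$ to be the last $k$ indices, and put $p_0=p-k$. Fix $\delta\in(0,1/2)$. Choose an integer $m$ with
\[
\sqrt{\kappa/\{m(1-\kappa)\}}<\delta/2.
\]
Divide the first $p_0$ indices into $m$ consecutive blocks, with sizes $d_1,\dots,d_m$ that differ by at most one. If $k>0$, let $I$ be block $m+1$. Write $X_j$ for the columns of $X$ in block $j$, $X_{<j}$ for those in earlier blocks, and $X_0$ for the first $p_0$ columns.

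\emph{The covariance.} Generate
\begin{equation}\label{eq:design}
X_1=E_1,\qquad X_j=X_{<j}B_j+E_j\quad(j\ge2).
\end{equation}
Here $E=(E_1,E_2,\dots)$ is standard normal, and the matrices $B_j$ have independent $\N(0,\lambda_j/n)$ entries, independent of $E$. Collect the $B_j$ in a strictly block upper triangular matrix $B$, so that $X(I-B)=E$. Given $B$, the rows of $X$ are independent $\N(0,\Sigma)$ with $\Sigma^{-1}=(I-B)(I-B)^\top$, and $\Gamma_I=I_k$.

Let $P_j$ project onto the span of the first $j$ blocks, with $P_0=0$. Put $P=P_m$, $Q_j=P_j-P_{j-1}$, $H_1=0$ and
\[
H_j=X_{<j}(X_{<j}^\top X_{<j}+nI/\lambda_j)^{-1}X_{<j}^\top\quad(j\ge2).
\]
Choose the constants $\lambda_2,\lambda_3,\dots$ in turn, so large that
\begin{equation}\label{eq:good1}
H_j\succeq(1-\delta)P_{j-1}\quad\text{for all }j
\end{equation}
with probability tending to one. This is possible because, by (F3), $\lambda_{\min}(X_{<j}^\top X_{<j}/n)$ exceeds, with probability tending to one, a positive constant that depends only on $\kappa$ and $\lambda_2,\dots,\lambda_{j-1}$.

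By (F3), $\|B\|$ is bounded by a constant with probability tending to one. Since $B^{m+1}=0$, the same is true of $\|(I-B)^{-1}\|$. So there is a finite $K(\delta)$ that bounds the condition number of $\Sigma$ with probability tending to one.

Put $u_j=1-(d_1+\dots+d_j)/n$, with $u_0=1$. We have $Q_jX_j=(I-P_{j-1})E_j$, and $I-P_{j-1}$ has rank $nu_{j-1}$ and is independent of $E_j$. By (F3) and the choice of $m$, with probability tending to one,
\begin{equation}\label{eq:good2}
Q_jX_jX_j^\top Q_j\succeq(1-\delta)\,nu_{j-1}Q_j\qquad(j\le m).
\end{equation}
The events \eqref{eq:good1} and \eqref{eq:good2} depend only on $X_0$.

\emph{The coefficients.} Put $g_n=n\gamma^2/p_0$, so that $g_n\to g$. Independently of $(B,E)$, draw independent vectors
\[
\omega_j\sim\N(0,a_jI_{d_j}/n),\qquad a_j=\frac{g_nu_m}{u_{j-1}u_j}\qquad(j\le m),
\]
and let $\omega=(\omega_1,\dots,\omega_m)$. Since $a_jd_j/n=g_nu_m(1/u_j-1/u_{j-1})$, the sums telescope to give
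\begin{equation}\label{eq:profile}
a_ju_{j-1}+\sum_{l>j}\E\|\omega_l\|^2=g_n\quad(j\le m),\qquad\E\|\omega\|^2=\gamma^2.
\end{equation}
For $h\in\R^k$, set
\[
\beta=(I-B)\begin{pmatrix}\omega\\ h/\sqrt n\end{pmatrix}.
\]
Then $\beta_I=h/\sqrt n$ and $\beta^\top\Sigma\beta=\|\omega\|^2+\|h\|^2/n=\gamma^2+O_p(n^{-1/2})$. Moreover
\begin{equation}\label{eq:eta}
X\beta=\eta+E_{m+1}h/\sqrt n,\qquad\text{where }\eta=\sum_{j\le m}E_j\omega_j.
\end{equation}

The first identity in \eqref{eq:profile} is the reason for the choice of $a_j$. The unknown matrices $B_l$ turn the signal in later blocks into isotropic noise along the span of earlier blocks. The variance $a_j$ supplies what is missing to bring the total to $g_n$ in every direction.

\begin{lemma}\label{lem:entropy}
Let $\mathcal L(\eta\mid X_0)$ be the conditional law of $\eta$ given $X_0$. With probability tending to one,
\[
\KL\{\mathcal L(\eta\mid X_0)\,\|\,\N(0,gP)\}\le\delta n.
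\]
\end{lemma}

\begin{proof}
Condition on an $X_0$ that satisfies \eqref{eq:good1} and \eqref{eq:good2}. The prior and the likelihood of $B_2,\dots,B_m$ factorise over columns. So these columns are conditionally independent and normal, and those of $B_j$ have covariance $(X_{<j}^\top X_{<j}+nI/\lambda_j)^{-1}$. The vector $\omega$ keeps its prior law and is independent of them.

Given also $\omega$, the vectors $E_j\omega_j$ are therefore independent, with laws $\N\{(I-H_j)X_j\omega_j,\ \|\omega_j\|^2H_j\}$. By \eqref{eq:good1}, we may write
\[
\eta=\sum_{j\le m}\Big\{(I-H_j)X_j\omega_j+\|\omega_j\|\big(\sqrt{1-\delta}\,P_{j-1}\xi_j+\xi_j'\big)\Big\}.
\]
Here $\xi_j\sim\N(0,I_n)$ and $\xi_j'\sim\N\{0,H_j-(1-\delta)P_{j-1}\}$ are independent of each other and of $\omega$. In the $j$th summand, the first term lies in the range of $P_j$ and the second in the range of $P_{j-1}$.

Let $\mathcal F_j$ be generated by $\omega_l$, $\xi_l'$ and $Q_i\xi_l$ for all $i,l>j$. The vectors $Q_i\eta$ with $i>j$ are $\mathcal F_j$-measurable. Given $\mathcal F_j$, the vector $Q_j\eta$ is a constant plus
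\[
Q_jX_j\omega_j+\sqrt{1-\delta}\sum_{l>j}\|\omega_l\|Q_j\xi_l.
\]
It is therefore conditionally normal on the range of $Q_j$. By \eqref{eq:good2}, its covariance is at least $(1-\delta)V_jQ_j$, where
\[
V_j=a_ju_{j-1}+\sum_{l>j}\|\omega_l\|^2.
\]

The law $\N(0,gP)$ is the product of the laws $\N(0,gQ_j)$. Apply the chain rule for relative entropy in the order $j=m,\dots,1$. By convexity, conditioning on $\mathcal F_j$ in place of $(Q_i\eta)_{i>j}$ can only increase the $j$th term. The formula for the relative entropy of normal laws then gives
\[
\KL\{\mathcal L(\eta\mid X_0)\,\|\,\N(0,gP)\}\le\frac{\E(\|\eta\|^2\mid X_0)}{2g}-\frac{p_0}2-\frac12\sum_{j\le m}d_j\E\log\frac{(1-\delta)V_j}{g}.
\]

Unconditionally, $\|\eta\|^2$ is $\|\omega\|^2$ times an independent $\chi^2_n$ variable. So $\|\eta\|^2/n\to\gamma^2=\kappa g$ in $L^1$, and the first two terms sum to $o_p(n)$. By \eqref{eq:profile}, $V_j\to g$ in $L^1$, and $V_j$ is bounded away from zero. So $\E\log(V_j/g)\to0$. The bound is thus
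\[
-\tfrac12p_0\log(1-\delta)+o_p(n)\le\delta p_0+o_p(n),
\]
and the lemma follows because $\kappa<1$.
\end{proof}

Given $K_n\to\infty$, we now let $\delta=\delta_n$ tend to zero so slowly that $K(\delta_n)\le K_n$, and that the events above still have probability tending to one. From here on we use this sequence of priors. For each $h$ it satisfies
\begin{equation}\label{eq:summary}
\begin{gathered}
\Pr\{(\beta,\Sigma)\in\Theta_n(K_n,h)\}\to1,\qquad\|H_{m+1}-P\|\pto0,\\
\KL\{\mathcal L(\eta\mid X_0)\,\|\,\N(0,gP)\}=o_p(n).
\end{gathered}
\end{equation}
For $k=0$, read $\Theta_n(K_n)$ for $\Theta_n(K_n,h)$ and omit the statement about $H_{m+1}$.

\subsection{The posterior}

Take $h=0$, so that $y_i\sim f(\cdot\mid\eta_i)$. Let $\nu$ be the posterior of $\eta$ given $(X_0,y)$, and let $\pi_i$ be its $i$th marginal. Let $r$ and $C$ be the mean and the covariance matrix of $\psi(y,\eta)$ under $\nu$.

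\begin{lemma}\label{lem:transfer}
With $(Y,M)$ from $\mathcal E_{s_*}$,
\[
(y_1,\pi_1)\dto(Y,\,T_Y\N(M,s_*)),\qquad\frac{\|(I-P)r\|^2}n\pto\frac1{v_*},\qquad\frac{\|C\|_F}n\pto0.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:design}, the column space $\mathcal V$ of $X_0$ is that of $(E_1,\dots,E_m)$, so it is uniformly distributed. By \eqref{eq:summary} and (F2), given $X_0$ we can couple $\eta$ with $\eta^0\sim\N(0,gP)$ so that $\E(\|\eta-\eta^0\|^2\mid X_0)=o_p(n)$.

Generate responses $y$ from $\eta$ and $y^0$ from $\eta^0$ with common uniform variables. Then $(\mathcal V,y^0)$ follows the reference model with $p_0$ covariates. Since $\zeta'$ is Lipschitz, $\|y-y^0\|^2=o_p(n)$.

The two models have the same law of the responses given the linear predictors. The chain rule for relative entropy therefore gives
\[
\E\{\KL(\nu\,\|\,\nu^0_{\mathcal V,y})\mid X_0\}\le\KL\{\mathcal L(\eta\mid X_0)\,\|\,\N(0,gP)\}=o_p(n).
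\]
Next, $\nu^0_{\mathcal V,y}$ is the exponential tilt of $\nu^0_{\mathcal V,y^0}$ by $(y-y^0)^\top\eta$. By (F1), every linear tilt has covariance at most $gP$. Hence
\[
\KL(\nu^0_{\mathcal V,y}\,\|\,\nu^0_{\mathcal V,y^0})\le g\|y-y^0\|^2/2=o_p(n).
\]
Two applications of (F2) and the triangle inequality now show that
\[
\Delta_n:=W_2(\nu,\nu^0_{\mathcal V,y^0})=o_p(\sqrt n).
\]

Let $\pi_i^0$ and $r^0$ be the counterparts of $\pi_i$ and $r$ in the reference model. We have $\sum_iW_2^2(\pi_i,\pi^0_i)\le\Delta_n^2$. So, for a uniformly chosen index $i$, the pairs $(y_i,\pi_i)$ and $(y_i^0,\pi_i^0)$ have the same limit law. The first claim follows from exchangeability and Lemma~\ref{lem:ref}(a).

The second claim follows from Lemma~\ref{lem:ref}(c), because $\|r-r^0\|\le\|y-y^0\|+\Delta_n/4$.

For the third, let $e$ be a unit vector. The function $e^\top\psi(y,\cdot)$ is $(1/4)$-Lipschitz. By (F1), its standard deviation under $\nu^0_{\mathcal V,y^0}$ is at most $\sqrt g/4$. Under $\nu$ it is therefore at most $(\sqrt g+\Delta_n)/4$. Thus $\|C\|=o_p(n)$. Since $\tr C\le n$, we get $\|C\|_F^2\le\|C\|\tr C=o_p(n^2)$.
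\end{proof}

\section{Proofs of Theorem~\ref{thm:lan} and Corollary~\ref{cor:inference}}

\begin{proof}[Proof of Theorem~\ref{thm:lan}]
Use the priors of Section~\ref{sec:S-prior}. By \eqref{eq:summary}, conditioning them on $\Theta_n(K_n,h)$ changes each marginal law by $o(1)$ in total variation. Such changes do not affect the asserted expansion, so we work with the unconditioned priors. Probabilities and expectations below refer to $h=0$.

\emph{Step 1: the complete data.} By \eqref{eq:eta}, the parameter $h$ only shifts the linear predictors by $\epsilon=E_{m+1}h/\sqrt n$. The likelihood ratio for $(B,E,\omega,y)$ is
\[
L_h=\prod_{i=1}^n\frac{f(y_i\mid\eta_i+\epsilon_i)}{f(y_i\mid\eta_i)}.
\]
Write $\psi=\psi(y,\eta)$. The $\epsilon_i$ are independent $\N(0,\|h\|^2/n)$ variables, independent of $(\eta,y)$. Given $\eta$, the $\psi_i$ are independent with $\E(\psi_i^2\mid\eta)=\zeta''(\theta_0+\eta_i)$. Taylor's theorem and Chebyshev's inequality give
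\[
\log L_h=\epsilon^\top\psi-\frac12\sum_i\epsilon_i^2\zeta''(\theta_0+\eta_i)+o_p(1)=\log\tilde L_h+o_p(1),
\]
where
\[
\tilde L_h=\exp\{\epsilon^\top\psi-\|h\|^2\|\psi\|^2/(2n)\}.
\]
Both $L_h$ and $\tilde L_h$ have mean one, and $\E\tilde L_h^2\le e^{\|h\|^2}$. Hence $\E|L_h-\tilde L_h|=2\E(\tilde L_h-L_h)_+\to0$.

Up to $o(1)$ in total variation, we may therefore use the law with density $\tilde L_h$. Under that law, $(X_0,\eta,y,B_{m+1})$ has its null distribution, and $E_{m+1}$ is a standard normal matrix shifted by $\psi h^\top/\sqrt n$.

\emph{Step 2: the observed data.} Integrate out $B_{m+1}$. Given $(X_0,y,\eta)$, the matrix $X_{m+1}$ has mean $\psi h^\top/\sqrt n$ and independent normal columns with covariance $N^{-1}$, where
\[
N=(I+\lambda_{m+1}X_0X_0^\top/n)^{-1}=I-H_{m+1}.
\]
Given only $(X_0,y)$, its law is the mixture of these normal laws over $\eta\sim\nu$. The chi-squared divergence of this mixture from the normal law with the same covariance and mean $rh^\top/\sqrt n$ is
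\[
\iint\exp\Big[\frac{\|h\|^2}n\{\psi(y,\eta)-r\}^\top N\{\psi(y,\eta')-r\}\Big]\nu(d\eta)\,\nu(d\eta')-1.
\]
The exponent is bounded by $4\|h\|^2$ in absolute value. Its mean square under $\nu\otimes\nu$ is
\[
\|h\|^4\tr(NCNC)/n^2\le\|h\|^4\|C\|_F^2/n^2,
\]
which tends to zero in probability by Lemma~\ref{lem:transfer}. So the divergence tends to zero in probability.

Consequently $P_{n,h}$ is within $o(1)$ in total variation of the law whose density with respect to $P_{n,0}$ is
\[
\exp\Big(h^\top S_n-\frac{\|h\|^2}{2}\,\frac{r^\top Nr}{n}\Big),\qquad S_n=\frac{X_{m+1}^\top Nr}{\sqrt n}.
\]
Under $P_{n,0}$, and given $(X_0,y)$, the statistic $S_n$ has law $\N\{0,(r^\top Nr/n)I_k\}$. By \eqref{eq:summary} and Lemma~\ref{lem:transfer}, $r^\top Nr/n\pto1/v_*$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inference}]
An expectation under $P_{n,h}$ lies between the infimum and the supremum of that expectation over $\Theta_n(K_n,h)$. By Theorem~\ref{thm:lan}, the experiments $(P_{n,h})_h$ converge to the experiment $\{\N(h,v_*I_k)\}_h$ (van der Vaart, 1998, Theorem 9.4).

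(a) Along any subsequence, choose a further one on which $(\phi_n,S_n)$ converges in distribution under $P_{n,0}$. By Le Cam's third lemma, the power under $P_{n,h}$ converges for every $h$. The limit is the power function of a test of level $a$ in the normal experiment (van der Vaart, 1998, Theorem 15.1). The first bound is then the Neyman--Pearson lemma. The second holds because the chi-squared test maximises the average power over the sphere $\|h\|=c$.

(b) Convergence along every sequence means uniform convergence on each $\Theta_n(K,h)$. By a diagonal argument there is a sequence $K_n\to\infty$ such that the convergence is uniform on $\Theta_n(K_n,h)$ for every $h\in\mathbb Q^k$. Apply Theorem~\ref{thm:lan} with this sequence. Then $\sqrt n\,\tilde\beta_I-h\dto L$ under $P_{n,h}$ for all $h\in\mathbb Q^k$.

So there is a randomised statistic $T$ in the normal experiment such that $T-h\sim L$ for these $h$ (van der Vaart, 1998, Theorem 9.3). By continuity this holds for all $h$. The law of such a statistic is a convolution with $\N(0,v_*I_k)$ (van der Vaart, 1998, Proposition 8.4).

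(c) This is the minimax theorem for locally asymptotically normal families (van der Vaart and Wellner, 1996, Theorem 3.11.5), applied to $(P_{n,h})_h$.
\end{proof}

\section{Proof of Theorem~\ref{thm:minimax}}\label{sec:S-minimax}

\emph{Lower bounds.} Use the prior of Section~\ref{sec:S-prior} with $k=0$ and $n+1$ observations, and treat the first observation as the new one. Let $\pi^-$ be the law of $\eta_1$ given all the covariates and all the responses except $y_1$. By Bayes' formula, $\pi_1=T_{y_1}\pi^-$.

The random measures $\pi^-$ are tight, because their means are the laws of $\eta_1$. The map $(y,\pi)\mapsto(y,T_y\pi)$ is continuous. It has a measurable left inverse, namely reweighting by $1/f(y\mid\cdot)$. So Lemma~\ref{lem:transfer} identifies every subsequential limit of $(y_1,\pi^-)$, and
\begin{equation}\label{eq:loo}
\pi^-\dto\N(M,s_*).
\end{equation}
Conditioning the prior on $\Theta_n(K_n)$ changes the joint law of parameters and data by $o(1)$ in total variation. So \eqref{eq:loo} also holds for the conditioned prior.

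The loss in \eqref{eq:mm1} is the mean squared error of $x_1^\top\tilde\beta$ as a predictor of $\eta_1$. Its Bayes risk is therefore at least the expected variance of $\pi^-$. The variance is lower semicontinuous under weak convergence, so the lower limit is at least $s_*$.

For \eqref{eq:mm2} and \eqref{eq:mm3}, put $q^-=\int f(1\mid z)\,\pi^-(dz)$. The Bayes risks are the expectations of $\min(q^-,1-q^-)$ and of the binary entropy of $q^-$. Both are bounded continuous functions of $q^-$, and $q^-\dto q(U)$ by \eqref{eq:loo}. This gives the stated limits.

\emph{Upper bounds.} Take any sequence of parameters satisfying \eqref{eq:regime}. Given $(X,y)$, the pair $(x_0^\top\beta,x_0^\top\be)$ is centred normal. By \eqref{eq:aggregate}, its covariance matrix converges in probability to that of $(Z,U)$. The function
\[
q(u)=\E\zeta'\{\theta_0+(1-s_*/\gamma^2)u+\sqrt{s_*}\,G\}
\]
is continuous and strictly increasing. By Jensen's inequality,
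\[
|\log q(u)|+|\log\{1-q(u)\}|\le c(1+|u|)
\]
for a constant $c$. Hence the conditional risks of the three rules converge in probability to the stated limits. The function $q$ is also continuous in $(\kappa,\gamma,\theta_0)$, and $c$ is locally bounded in them. So the same holds with estimated constants, which completes the proof of Proposition~\ref{prop:plug}.

It remains to check uniform integrability when the true constants are used. Let $\tilde X=X\Sigma^{-1/2}$, a standard normal matrix. Since $\|X\hat b\|\le g\sqrt n$,
\[
\hat b^\top\Sigma\hat b\le g^2n/\lambda_{\min}(\tilde X^\top\tilde X).
\]
By (F3), the right-hand side exceeds a suitable constant only with exponentially small probability. Its fourth moment is $O(n^4)$, because $\tr(\tilde X^\top\tilde X)^{-1}$ is a sum of $p$ inverse $\chi^2_{n-p+1}$ variables. By the Cauchy--Schwarz inequality, its second moment is bounded.

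So the unconditional risks converge along every sequence of parameters in $\Theta_n(\infty)$, and hence uniformly. \qed

\section{Proof of Proposition~\ref{prop:dy}}

The use of the Cauchy--Schwarz inequality here follows Bean et al.\ (2013) and Taheri et al.\ (2020). Put $v=\sigma^2/\mu^2$, so that $Z_*=\mu U$ in \eqref{eq:scalar}. Use the notation of Section~\ref{sec:S-scalar} for the corresponding $s$. The variable $Q$ is a bounded, nonzero function of $(Y,U)$.

Integration by parts in $G$ and \eqref{eq:se} give $\E(GQ)=-\kappa^{3/2}\sigma/b$. Hence $\{\E(GQ)\}^2=\kappa\E Q^2$. Also $\E(\hat ZQ)=\E(ZQ)=0$. With $a=\gamma^2/\E\hat Z^2$, we obtain
\[
\kappa^2v\,\E Q^2=\big[\E\{(U-a\hat Z)Q\}\big]^2\le\E(U-a\hat Z)^2\,\E Q^2.
\]
The inequality is strict. Indeed
\[
U-a\hat Z=(1-\E M^2/\E\hat Z^2)\,U-asR,
\]
where $\E M^2<\E\hat Z^2$ and $R$ is bounded. So $U-a\hat Z$ is unbounded and cannot be proportional to $Q$.

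Since $\E(U\hat Z)=\gamma^2$ and $\E\hat Z^2=\gamma^2-e(s)$, it follows that
\[
\kappa^2v<\gamma^2+\kappa v-\frac{\gamma^4}{\gamma^2-e(s)},\qquad\text{that is,}\qquad
\frac1{e(s)}>\frac1{\gamma^2}+\frac1{\kappa(1-\kappa)v}.
\]
Thus $D(s)>0$. As $D$ is increasing, $s>s_*$, and therefore $v>v_*$. \qed

\section*{References}
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}\small

Advani M, Ganguli S (2016). An equivalence between high dimensional Bayes optimal inference and M-estimation. \emph{Advances in Neural Information Processing Systems}, 29.

Aubin B, Krzakala F, Lu YM, Zdeborov\'a L (2020). Generalization error in high-dimensional perceptrons: approaching Bayes error with convex optimization. \emph{Advances in Neural Information Processing Systems}, 33.

Barbier J, Krzakala F, Macris N, Miolane L, Zdeborov\'a L (2019). Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proceedings of the National Academy of Sciences}, 116, 5451--5460.

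Bean D, Bickel PJ, El Karoui N, Yu B (2013). Optimal M-estimation in high-dimensional regression. \emph{Proceedings of the National Academy of Sciences}, 110, 14563--14568.

Brascamp HJ, Lieb EH (1976). On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{Journal of Functional Analysis}, 22, 366--389.

Cand\`es EJ, Sur P (2020). The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression. \emph{Annals of Statistics}, 48, 27--42.

Chen X, Liu L, Mukherjee R (2024). Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.

Davidson KR, Szarek SJ (2001). Local operator theory, random matrices and Banach spaces. In \emph{Handbook of the Geometry of Banach Spaces}, volume 1, 317--366. North-Holland.

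Diaconis P, Freedman D (1984). Asymptotics of graphical projection pursuit. \emph{Annals of Statistics}, 12, 793--815.

Dicker LH (2013). Optimal equivariant prediction for high-dimensional linear models with arbitrary predictor covariance. \emph{Electronic Journal of Statistics}, 7, 1806--1834.

Giri N, Kiefer J (1964). Local and asymptotic minimax properties of multivariate tests. \emph{Annals of Mathematical Statistics}, 35, 21--35.

Guo D, Wu Y, Shamai S, Verd\'u S (2011). Estimation in Gaussian noise: properties of the minimum mean-square error. \emph{IEEE Transactions on Information Theory}, 57, 2371--2385.

James W, Stein C (1961). Estimation with quadratic loss. \emph{Proceedings of the Fourth Berkeley Symposium on Mathematical Statistics and Probability}, 1, 361--379.

Otto F, Villani C (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{Journal of Functional Analysis}, 173, 361--400.

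S\'aenz M, Sur P (2026). Characterizing finite-dimensional posterior marginals in high-dimensional GLMs via leave-one-out. arXiv:2601.00091.

Salehi F, Abbasi E, Hassibi B (2019). The impact of regularization on high-dimensional logistic regression. \emph{Advances in Neural Information Processing Systems}, 32.

Sterzinger P (2026). Proportional-limit asymptotics for Diaconis--Ylvisaker-penalised logistic regression with fitted intercept. arXiv:2609.09831.

Sterzinger P, Kosmidis I (2026). Diaconis--Ylvisaker prior penalized likelihood for $p/n\to\kappa\in(0,1)$ logistic regression. \emph{Biometrika}, 113(2), asag014. arXiv:2311.07419.

Sur P, Cand\`es EJ (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. \emph{Proceedings of the National Academy of Sciences}, 116, 14516--14525.

Taheri H, Pedarsani R, Thrampoulidis C (2020). Sharp asymptotics and optimal performance for inference in binary models. \emph{Proceedings of AISTATS}, PMLR 108.

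Taheri H, Pedarsani R, Thrampoulidis C (2021). Fundamental limits of ridge-regularized empirical risk minimization in high dimensions. \emph{Proceedings of AISTATS}, PMLR 130.

Talagrand M (2011). \emph{Mean Field Models for Spin Glasses, Volume I}. Springer.

van der Vaart AW (1998). \emph{Asymptotic Statistics}. Cambridge University Press.

van der Vaart AW, Wellner JA (1996). \emph{Weak Convergence and Empirical Processes}. Springer.

Zellner A (1986). On assessing prior distributions and Bayesian regression analysis with $g$-prior distributions. In \emph{Bayesian Inference and Decision Techniques}, 233--243. North-Holland.

Zhao Q, Sur P, Cand\`es EJ (2022). The asymptotic distribution of the MLE in high-dimensional logistic models: arbitrary covariance. \emph{Bernoulli}, 28, 1835--1861.

\endgroup
\end{document}
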